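\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\numberwithin{equation}{section}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Lie}{Lie}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\Qpbar}{\bar{\mathbb{Q}}_p}
\newcommand{\Qb}{\breve{\mathbb{Q}}_p}
\newcommand{\Kb}{\breve{K}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Ga}{\mathbb{G}_a}
\newcommand{\Fcal}{\mathcal{F}}
\newcommand{\Ucal}{\mathcal{U}}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\lf}{\mathfrak{l}}
\newcommand{\hf}{\mathfrak{h}}
\newcommand{\tf}{\mathfrak{t}}
\newcommand{\rf}{\mathfrak{r}}
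\newcommand{\cris}{\mathrm{cris}}
\newcommand{\dR}{\mathrm{dR}}
\renewcommand{\phi}{\varphi}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}
\newtheorem{expl}[theo]{Example}
\theoremstyle{definition}
\newtheorem{defn}[theo]{Definition}

\begin{document}
\title[Monodromy groups of crystalline representations]{On the algebraic monodromy groups of crystalline representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the inverse problem for crystalline representations of a given finite extension $K$ of $\Qp$: we determine the linear algebraic groups, over $\Qp$ and over $\Qpbar$, that occur as the Zariski closure of the image of such a representation. The groups need not be connected or reductive. As a special case we obtain the groups attached to $p$-divisible groups over $\Ocal_K$.
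\end{abstract}
\maketitle

\section{Introduction}

Let $K$ be an extension of $\Qp$ of finite degree $d$, with absolute Galois group $\Gamma_K$. The \emph{algebraic monodromy group} of a $p$-adic representation of $\Gamma_K$ is the Zariski closure of its image. The problem of describing these groups for the representations of $p$-adic Hodge theory goes back to Sen \cite{Sen} and Serre \cite{Serre}.

The general existence results known so far concern the inertia group, that is, fields with algebraically closed residue field. Wintenberger \cite{Win86} studied the problem in this setting. Miaofen Chen \cite{ChenMiaofen} and Gleason, Lim and Xu \cite{GLX} showed that a Hodge--Newton irreducible isocrystal with connected reductive structure group has, over a suitable extension of the base field, a filtration whose monodromy group contains the derived group. Over a fixed $K$ there are lists in small dimension, the most recent being that of Moqing Chen \cite{ChenMoqing} for supersingular abelian surfaces over $\Qp$. For the analogous problem over $\Q$ see \cite{Tang}.

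Here we give the answer for crystalline representations, for every $K$ and every linear algebraic group. It does depend on $K$. For instance, if $D$ is a central division algebra of degree $n>1$ over $\Qp$, then $\mathrm{PGL}_1(D)$ always occurs, while $\SL_1(D)$ occurs exactly when $n$ and $d$ have a common factor. The orthogonal group of a hyperbolic plane never occurs.

Write $\Kb$ for the completed maximal unramified extension of $K$ and $\sigma_K$ for its Frobenius over $K$. Let $L$ be a linear algebraic group over $\Qp$ whose identity component $L^\circ$ is reductive. An element of $L(\Qp)$ is \emph{compact} if it lies in a compact subgroup. A \emph{monodromy datum} for $L$ is a pair $(g,\mu)$, where $g\in L(\Qp)$ is compact and $\mu:\Gm\to L_{\Kb}$ is a cocharacter, such that
\begin{itemize}
\item[(M1)] $g\,\sigma_K(\mu)\,g^{-1}=\mu$;
\item[(M2)] $g$ generates the group $\pi_0(L)$ of geometric connected components;
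\item[(M3)] $L/N_\mu$ is commutative, where $N_\mu$ is the smallest closed normal $\Qp$-subgroup through which $\mu$ factors.
\end{itemize}

\begin{theo}\label{main1}
There is a crystalline representation $\Gamma_K\to L(\Qp)$ with Zariski dense image if and only if $L$ has a monodromy datum. The Hodge types of these representations are exactly the conjugacy classes of the cocharacters $\mu$ that appear in monodromy data.
\end{theo}

Now let $G$ be any linear algebraic group, with unipotent radical $U$. Put $L=G/U$ and $\bar U=U/[U,U]$, so that $\bar U$ is a representation of $L$. For a representation $V$ of $L$ let $n_\mu(V)$ be the number of negative weights of $\mu$ on $V$, counted with multiplicity.

\begin{theo}\label{main2}
Let $G$ be defined over $\Qp$. There is a crystalline representation $\Gamma_K\to G(\Qp)$ with Zariski dense image if and only if $L$ has a monodromy datum $(g,\mu)$ such that
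\begin{equation}\label{bound}
\dim\Hom_L(\bar U,V)\leq \dim V^L+d\cdot n_\mu(V)
\end{equation}
for every irreducible representation $V$ of $L$ over $\Qp$. The Hodge types that occur are exactly the classes of these $\mu$.
\end{theo}

With coefficients in $\Qpbar$ the rationality condition disappears, and only the degree of $K$ matters.

\begin{theo}\label{main3}
Let $G$ be defined over $\Qpbar$. There is a crystalline representation $\Gamma_K\to G(\Qpbar)$ with Zariski dense image if and only if $\pi_0(G)$ is cyclic and $L$ has cocharacters $\mu_1,\dots,\mu_d$ with the following properties.
\begin{itemize}
\item[(i)] The quotient of $L$ by the closed normal subgroup that they generate is commutative.
\item[(ii)] For every irreducible representation $V$ of $L$,
\[\dim\Hom_L(\bar U,V)\leq\dim V^L+\sum_{i=1}^d n_{\mu_i}(V).\]
\end{itemize}
\end{theo}

In Section 3 we show that the crystalline fibre functor of a representation with dense image in $L$ is isomorphic to that of an unramified representation. This produces $g$. In Section 4 we start from $(g,\mu)$, construct a sufficiently general Frobenius, and then take a filtration in general position. For $\GL_n$, the device of choosing a Frobenius with finitely many stable subspaces and a filtration transverse to all of them is used by Breuil and Schneider \cite[Proposition 3.2]{BreuilSchneider} and by Hellmann \cite[\S5]{Hellmann}; see also \cite{FontaineRapoport}. As in \cite{Hellmann}, the conditions on the filtration are Zariski open once the Frobenius is fixed, and this is why we need not enlarge $K$. Section 5 treats unipotent radicals and coefficients.

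\section{Filtered $\phi$-modules with $L$-structure}

Let $K_0\subset K$ be the maximal unramified subfield and $f=[K_0:\Qp]$. Let $\Qb\subset\Kb$ be the completed maximal unramified extension of $\Qp$ and $\sigma$ its Frobenius. We fix an algebraic closure $C\supset\Qpbar$ of $\Kb$ and write $I_K\subset\Gamma_K$ for the inertia group. Until the end of Section 4, $L$ is a linear algebraic group over $\Qp$ with $L^\circ$ reductive. Note that every representation of $L^\circ$ is a direct summand of the restriction of a representation of $L$.

\subsection{Isocrystals}
We need the following results of Kottwitz, see \cite{Ko85} and \cite[\S\S4, 7]{Ko97}.

\begin{theo}\label{kottwitz}
Let $F\subset\Qb$ be finite over $\Qp$, with Frobenius $\sigma_F$. Let $H$ be a connected reductive group over $F$, and let $\Lambda$ be the group of inertia coinvariants of $\pi_1(H)$.

\noindent{\rm (i)} There is a surjective homomorphism $\kappa:H(\Qb)\to\Lambda$, functorial in $H_{\Qb}$, compatible with $\sigma_F$, and equal to the valuation for $H=\Gm$. Its restriction to $H(F)$ has open kernel and image $\Lambda^{\sigma_F}$.

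\noindent{\rm (ii)} Call $b\in H(\Qb)$ basic if its Newton cocharacter $\nu_b$ is central. Then $\kappa$ induces a bijection between the basic $\sigma_F$-conjugacy classes and the coinvariants $\Lambda_{\sigma_F}$. For basic $b$, $\nu_b$ is the unique central fractional cocharacter defined over $F$ with the same image as $\kappa(b)$ in $\Lambda_{\sigma_F}\otimes\Q$.
\end{theo}

From now on $\Lambda$ and $\kappa$ refer to $L^\circ$, and $\mu^\natural\in\Lambda$ is the class of a cocharacter $\mu$. By functoriality $\ker\kappa$ is normal in $L(\Qb)$. We write $\bar c$ for the image of $c\in L(\Qb)$ in
\[\widetilde\Lambda=L(\Qb)/\ker\kappa.\]
This group is an extension of a subgroup of $\pi_0(L)$ by $\Lambda$, and $\sigma$ acts on it.

For $c\in L(\Qb)$, the element $\tau=c\sigma^f$ of $L(\Qb)\rtimes\sigma^{\Z}$ acts on $V\otimes\Qb$ for every $V\in\Rep L$. We say that $\tau$ has \emph{slope zero} if all these isocrystals are isoclinic of slope zero. In this case, by the theorem of Dieudonn\'e and Manin,
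\[\omega_\tau(V)=(V\otimes\Qb)^{\tau=1}\]
is a $K_0$-structure on $V\otimes\Qb$. So $\omega_\tau$ is a fibre functor over $K_0$, and $L_\tau=\Aut^\otimes(\omega_\tau)$ is a $K_0$-form of $L_{\Qb}$. The $K$-rational cocharacters of $L_\tau$ are the cocharacters $\mu$ of $L_{\Kb}$ with $c\,\sigma_K(\mu)\,c^{-1}=\mu$.

If $g\in L(\Qp)$ is compact, it preserves a lattice in every $V$, so $g\sigma^f$ has slope zero. Moreover $\bar g$ has finite order, because $\ker\kappa\cap L(\Qp)$ is open.

\begin{lem}\label{conj}
Suppose that $\tau=c\sigma^f$ and $\tau'=c'\sigma^f$ have slope zero and that $\bar c=\bar c'$. Then $\tau$ and $\tau'$ are conjugate under $L^\circ(\Qb)$.
\end{lem}
\begin{proof}
The $K_0$-group $H=L_{\tau'}^\circ$ has $H(\Qb)=L^\circ(\Qb)$, and its Frobenius is conjugation by $\tau'$. Let $h=cc'^{-1}\in\ker\kappa$. The isocrystal attached to $h$ and to the representation $\omega_{\tau'}(V)$ of $H$ is $(V\otimes\Qb,\tau)$. Taking $V$ faithful we get $\nu_h=0$. By Theorem \ref{kottwitz}(ii), $h$ is Frobenius-conjugate to $1$, which is the claim.
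\end{proof}

Call an element of $L(\Qp)$ \emph{$\mathrm{Ad}$-compact} if its image in $\GL(\Lie L)$ is compact.

\begin{lem}\label{alcove}
Every coset of $\ker\kappa\cap L(\Qp)$ in $L(\Qp)$ contains a non-empty open set of $\mathrm{Ad}$-compact elements.
\end{lem}
\begin{proof}
The group $L(\Qp)$ acts on the building of the adjoint group of $L^\circ$. The $\Qp$-points of the simply connected cover of this adjoint group map to $\ker\kappa$ and act transitively on the alcoves. Hence every coset meets the stabilizer $S$ of a given alcove. The group $S$ is open. Its subgroup $S\cap L^\circ(\Qp)$ has finite index and has relatively compact image in the adjoint group.
\end{proof}

\subsection{Filtrations and Galois representations}
A cocharacter $\mu$ defines a filtration $\Fil_\mu$ on every representation, $\Fil^i_\mu$ being the sum of the weight spaces of weight $\geq i$. The \emph{weights} of a crystalline representation $V$ are the jumps of the filtration on $D_{\dR}(V)$, so that $\Qp(1)$ has weight $-1$. A filtered $\phi$-module $D$ is weakly admissible if $t_H(D')\leq t_N(D')$ for all $\phi$-stable $D'\subset D$, with equality for $D'=D$. We use three known results.

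\begin{theo}\label{known}
{\rm (i)} {\rm (\cite[IV.2]{Saavedra}, \cite{Ziegler})} Let $H$ be a linear algebraic group in characteristic zero and $\omega$ a fibre functor on $\Rep H$ over a field $k$. Every exact tensor filtration of $\omega$ is of the form $\Fil_\mu$ for a $k$-rational cocharacter $\mu$ of $\Aut^\otimes(\omega)$.

\noindent{\rm (ii)} {\rm (\cite{ColmezFontaine})} Over $K$ and over $\Kb$, the functors $D_{\cris}$ and $V_{\cris}$ are quasi-inverse tensor equivalences between crystalline representations and weakly admissible filtered $\phi$-modules.

\noindent{\rm (iii)} {\rm (\cite[1.20]{RapoportZink}, \cite{Win97}, \cite{ColmezFontaine})} Let $b\in L^\circ(\Qb)$ and let $\mu$ be a cocharacter of $L^\circ_{\Kb}$. Suppose that $D(V)=(V\otimes\Qb,b\sigma,\Fil_\mu)$ is weakly admissible for all $V\in\Rep L^\circ$. Then the fibre functor $V\mapsto V_{\cris}(D(V))$ on $\Rep L^\circ$ is isomorphic to the forgetful functor if and only if $\kappa(b)=\mu^\natural$ in $\Lambda_\sigma$.
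\end{theo}

\begin{rem}\label{unram}
A weakly admissible module whose only weight is $0$ is isoclinic of slope zero. Hence a crystalline representation whose only weight is $0$ is unramified. This applies to crystalline representations with finite image.
\end{rem}

A continuous homomorphism from $\Gamma_K$ to the $\Qp$-points of a linear algebraic group is \emph{crystalline} if its composite with every representation of the group is crystalline. Let $\rho:\Gamma_K\to L(\Qp)$ be crystalline. By the remark, $\rho(I_K)\subset L^\circ(\Qp)$. Thus we have a filtered fibre functor
\begin{equation}\label{inertial}
V\longmapsto (V\otimes B_{\cris})^{I_K}
\end{equation}
on $\Rep L^\circ$. By Steinberg's theorem $H^1(\Qb,L^\circ)$ is trivial, so this functor is isomorphic to $V\mapsto V\otimes\Qb$. After the choice of an isomorphism the filtration is $\Fil_\mu$ for some $\mu$.

\begin{defn}
The $L^\circ(C)$-conjugacy class of $\mu$ is the \emph{Hodge type} of $\rho$. The Hodge type of a crystalline representation with values in a group $G$ with unipotent radical $U$ is that of its projection to $G/U$.
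\end{defn}

\section{The monodromy datum of a crystalline representation}

We first prove that the conditions in Theorem \ref{main1} are necessary.

\begin{prop}\label{necessary}
Let $\rho:\Gamma_K\to L(\Qp)$ be crystalline with Zariski dense image. Then $L$ has a monodromy datum $(g,\mu)$ with $\mu$ in the Hodge type of $\rho$.
\end{prop}
\begin{proof}
The map $\Gamma_K\to\pi_0(L)$ is surjective and unramified. So $\pi_0(L)$ is generated by the image of a Frobenius element, and every component has a $\Qp$-point. Let $m$ be the order of $\pi_0(L)$.

\emph{Step 1: coordinates.} Choose a trivialization of \eqref{inertial}. For $V\in\Rep L$ it gives
\[D_{\cris}(V)\otimes_{K_0}\Qb=V\otimes\Qb.\]
The commuting operators $\phi\otimes\sigma$ and $1\otimes\sigma^f$ become $b\sigma$ and $\tau=c\sigma^f$, with $b\in L^\circ(\Qb)$ and $c\in L(\Qb)$. The operator $\tau$ has slope zero and $\omega_\tau=D_{\cris}$. On representations of $\pi_0(L)$ the element $c$ acts as the Frobenius of $\Gamma_K$, so $c$ generates $\pi_0(L)$. By Theorem \ref{known}(i) the Hodge filtration is $\Fil_\mu$ for a cocharacter with
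\begin{equation}\label{rational}
c\,\sigma_K(\mu)\,c^{-1}=\mu .
\end{equation}
By Theorem \ref{known}(iii) we have $\kappa(b)=\mu^\natural$ in $\Lambda_\sigma$. Changing the trivialization changes $\kappa(b)$ by an arbitrary element of $(1-\sigma)\Lambda$. So we may assume that $\bar b=\mu^\natural$ in $\Lambda$.

\emph{Step 2: $\bar c$ is fixed by $\sigma$ and has finite order.} From \eqref{rational} we get $\bar c\,\sigma^f(\bar b)\,\bar c^{-1}=\bar b$. Since $b\sigma$ and $\tau$ commute, $b\,\sigma(c)=c\,\sigma^f(b)$. Therefore
\[\bar b\,\sigma(\bar c)=\bar c\,\sigma^f(\bar b)=\bar b\,\bar c,\]
and $\sigma(\bar c)=\bar c$. Write $\tau^m=c_m\sigma^{fm}$. Then $c_m\in L^\circ(\Qb)$ and $\kappa(c_m)=\bar c^{\,m}\in\Lambda^\sigma$. As $\tau$ has slope zero, this element vanishes in $\Lambda_{\sigma^{fm}}\otimes\Q$ by Theorem \ref{kottwitz}(ii). Being $\sigma$-invariant, it is a torsion element.

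\emph{Step 3: the element $g$.} The component of $c$ has a $\Qp$-point, and $\kappa$ maps $L^\circ(\Qp)$ onto $\Lambda^\sigma$. Hence there is $g\in L(\Qp)$ with $\bar g=\bar c$. By Lemma \ref{alcove} we may take $g$ to be $\mathrm{Ad}$-compact. A power $g^r$ lies in $\ker\kappa$, so every $\Qp$-rational character of $L^\circ$ takes a unit value on it. Thus $g^r$ is compact both in the maximal torus quotient and in the adjoint quotient of $L^\circ$. The map from $L^\circ$ to the product of these quotients is finite, so $g$ is compact.

By Lemma \ref{conj} there is $y\in L^\circ(\Qb)$ with $y\tau y^{-1}=g\sigma^f$. The pair $(g,y\mu y^{-1})$ satisfies (M1) by \eqref{rational}, and it satisfies (M2). Finally, the projection of $\rho$ to $L/N_\mu$ is unramified by Remark \ref{unram}. Its image is commutative and Zariski dense, which gives (M3).
\end{proof}

\section{Filtrations in general position}

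In this section we fix a pair $(g,\mu)$, with $g$ compact, satisfying (M1), (M2) and the following condition. Put $\lf=\Lie L$.
\begin{itemize}
\item[(M3$'$)] Every simple ideal of $\lf_C$ is conjugate, under the group generated by $\pi_0(L)$ and $\Gal(\Qpbar/\Qp)$, to one on which $\mu$ acts non-trivially.
\end{itemize}
This follows from (M3). Indeed, the simple ideals that violate (M3$'$) add up to an $L$-stable semisimple ideal defined over $\Qp$, and the action of $L$ on this ideal factors through $L/N_\mu$. We prove the following statement, whose extra generality is needed for Theorem \ref{main3}.

\begin{theo}\label{existence}
There is a crystalline representation $\Gamma_K\to L(\Qp)$ of Hodge type $\mu$ whose algebraic monodromy group $H$ contains $N_\mu$ and maps onto every commutative quotient of $L$.
\end{theo}

If (M3) holds, then $H=L$. So Theorem \ref{main1} follows from Proposition \ref{necessary} and Theorem \ref{existence}.

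\subsection{The choice of the Frobenius}
By Theorem \ref{kottwitz} there is a basic $b\in L^\circ(\Qb)$ with $\kappa(b)=\mu^\natural$ in $\Lambda$. Put $\nu=\nu_b$. We have
\[(g\sigma^f)(b\sigma)(g\sigma^f)^{-1}=b'\sigma,\qquad b'=g\,\sigma^f(b)\,g^{-1}.\]
The element $b'$ is basic with Newton cocharacter $g\nu g^{-1}$, and $\kappa(b')=\mu^\natural$ by (M1). Hence there is $y\in L^\circ(\Qb)$ with $y(b'\sigma)y^{-1}=b\sigma$. It follows that $g\nu g^{-1}=\nu$, so that $\nu$ is central in $L$ by (M2). Applying $\kappa$ we also find $\kappa(y)\in\Lambda^\sigma$.

Since $\nu$ is central, conjugation by $b\sigma$ has slope zero on the coordinate ring of $L_{\Qb}$. It therefore defines a $\Qp$-form $J$ of $L_{\Qb}$, and $J(\Qp)$ is the centralizer of $b\sigma$ in $L(\Qb)$. The map $\kappa:J^\circ(\Qp)\to\Lambda^\sigma$ is onto. After multiplying $y$ on the left by an element of $J^\circ(\Qp)$ we may thus assume $\kappa(y)=0$. Put
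\[\tau_1=yg\sigma^f,\qquad \gamma_1=(b\sigma)^f\tau_1^{-1}.\]
Then $\tau_1$ commutes with $b\sigma$, so $\gamma_1\in J(\Qp)$, and $\gamma_1$ generates $\pi_0(L)$. By Lemma \ref{alcove}, applied to $J$, the coset $\gamma_1(\ker\kappa\cap J(\Qp))$ contains a non-empty open set $\Ucal$ of $\mathrm{Ad}$-compact elements.

\begin{lem}\label{descent}
For $\gamma\in\Ucal$ the operator $\tau=\gamma^{-1}(b\sigma)^f$ commutes with $b\sigma$, has slope zero, and is conjugate to $g\sigma^f$ under $L^\circ(\Qb)$.
\end{lem}
\begin{proof}
The first assertion is clear. If $\gamma=\gamma_1z$, then $\tau=z^{-1}\tau_1=c\sigma^f$ with $\bar c=\bar g$. Let $m$ be the order of $\pi_0(L)$ and write $\tau^m=c_m\sigma^{fm}$, with $c_m\in L^\circ(\Qb)$. On $\lf\otimes\Qb=(\Lie J)\otimes\Qb$ the operator $\tau$ acts as $\mathrm{Ad}(\gamma)^{-1}\otimes\sigma^f$, which preserves a lattice. Hence $c_m$ is basic with respect to $\sigma^{fm}$. Since $\kappa(c_m)=\bar g^{\,m}$ is torsion, its Newton cocharacter vanishes. So $\tau$ has slope zero, and Lemma \ref{conj} applies.
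\end{proof}

\begin{lem}\label{generic}
There are an element $\gamma\in\Ucal$, a $\Qp$-torus $A\subset J$ and a maximal torus $T\subset L_C=J_C$ normalized by $\gamma$ with the following properties.

\noindent{\rm (i)} $A_C=(T^\gamma)^\circ$, and a power of $\gamma$ generates a Zariski dense subgroup of $A$.

\noindent{\rm (ii)} No root of $T$ is trivial on $A_C$.

\noindent{\rm (iii)} Write $\lf_C=\tf\oplus\rf$, where $\tf=\Lie T$ and $\rf$ is the sum of the root spaces. Every $\gamma$-stable subspace of $\lf_C$ is the sum of its intersections with $\tf$ and $\rf$, and $\rf$ has only finitely many $\gamma$-stable subspaces.
\end{lem}
\begin{proof}
We use standard facts on semisimple automorphisms, for which see \cite[\S\S7, 8]{Steinberg} and \cite[1.1, 1.3, 3.3]{KottwitzShelstad}. The semisimple elements whose connected centralizer is a torus contain a dense Zariski open subset of the component $\gamma_1J^\circ$. As $\Ucal$ is Zariski dense in this component, it contains such an element $\gamma_0$. Let $A$ be its connected centralizer.

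The element $\gamma_0$ normalizes a Borel subgroup of $L_C^\circ$ and a maximal torus $T$ in it. The sum of the positive coroots is a cocharacter of $(T^{\gamma_0})^\circ$. So no root is trivial on $(T^{\gamma_0})^\circ\subset A_C$, and hence $A_C\subset T$. This gives $A_C=(T^{\gamma_0})^\circ$ and (ii).

Some power $\gamma_0^r$ with $r\geq1$ lies in $A$. For each of the countably many non-trivial characters $\chi$ of $A_C$, the set of $a\in A(\Qp)$ with $\chi(\gamma_0^ra^r)=1$ is closed and nowhere dense. By Baire's theorem there is an $a$ outside all these sets such that $\gamma=\gamma_0a\in\Ucal$. This element acts on $T$ in the same way as $\gamma_0$, and $\gamma^r$ generates a Zariski dense subgroup of $A$. This proves (i).

By (i), a $\gamma$-stable subspace of $\lf_C$ is the sum of its weight spaces under $A_C$. By (ii), the weight zero part of $\lf_C$ is $\tf$. The roots with a given restriction to $(T^\gamma)^\circ$ form a single $\gamma$-orbit \cite[1.3]{KottwitzShelstad}. Hence on each of the other weight spaces $\gamma$ has a cyclic vector, namely a root vector. An endomorphism with a cyclic vector has finitely many stable subspaces.
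\end{proof}

We fix $\gamma$, $A$ and $T$ as in the lemma and put $\tau=\gamma^{-1}(b\sigma)^f$. Then $\phi=b\sigma$ is a Frobenius on the $K_0$-vector spaces $\omega_\tau(V)$, and $\phi^f=\gamma$ on these spaces. Being central in $L$, $\nu$ is a fractional cocharacter of $A$.

\subsection{Weak admissibility}
By Lemma \ref{descent} and (M1), the group $L_\tau$ has a $K$-rational cocharacter that is $L^\circ(C)$-conjugate to $\mu$. Let $P\subset L^\circ_{\tau,K}$ be the stabilizer of the corresponding filtration. Then
\[\Fcal=L^\circ_{\tau,K}/P\]
is the $K$-variety of filtrations of $\omega_\tau\otimes K$ of type $\mu$. Its big cell is an affine space over $K$, so $\Fcal(K)$ is Zariski dense in $\Fcal_C$. A point $x\in\Fcal(K)$ defines an exact tensor functor
\[D_x(V)=(\omega_\tau(V),\phi,\Fil_x)\]
from $\Rep L$ to filtered $\phi$-modules over $K$.

Only finitely many Borel subgroups of $L^\circ_C$ contain $T$. Let $\Fcal_1\subset\Fcal_C$ be the intersection of their open orbits. It is Zariski open and dense.

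\begin{lem}\label{degree}
Let $x\in\Fcal_1(C)$, let $V\in\Rep L$, and let $v\in V_C$ span a $\gamma$-stable line. Suppose that the character $\chi_A$ by which $A$ acts on $v$ is defined over $\Qp$. If $v\in\Fil^i_x$, then $i\leq\langle\chi_A,\nu\rangle$.
\end{lem}
\begin{proof}
Write $v=\sum_{\lambda\in S}v_\lambda$ as a sum of non-zero weight vectors for $T$. The set $S\subset X^*(T)$ is $\gamma$-stable, and all its elements restrict to $\chi_A$. Let $\chi\in X^*(T)_\Q$ be their average. It is fixed by $\gamma$.

The element $\gamma$ acts on $T$ with finite order. Choose an inner product on $X^*(T)_\Q$ that is invariant under $\gamma$ and the Weyl group. It identifies $\chi$ with an element of $X_*(A)_\Q$. By Lemma \ref{generic}(ii) there are regular elements $\eta\in X_*(A)_\Q$ arbitrarily close to $\chi$. Let $B\supset T$ be the Borel subgroup whose roots are positive on $\eta$. If $\eta$ is close enough to $\chi$, then $\chi$ is dominant for $B$.

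Let $\mu_B\in X_*(T)$ be the $B$-antidominant cocharacter that is $L^\circ(C)$-conjugate to $\mu$. The open $B$-orbit in $\Fcal_C$ is the orbit of $\Fil_{\mu_B}$. So $\Fil_x=u\Fil_{\mu_B}$ with $u$ in the unipotent radical of $B$. The weights of $\eta$ in $u^{-1}v-v$ are strictly larger than $\langle\chi_A,\eta\rangle$. Hence for $\lambda\in S$ the $\lambda$-component of $u^{-1}v$ is still $v_\lambda$. Since $u^{-1}v\in\Fil^i_{\mu_B}$, we get $\langle\lambda,\mu_B\rangle\geq i$ for all $\lambda\in S$.

Let $Z$ be the connected centre of $L^\circ$. As a $\Qp$-torus it is also the connected centre of $J^\circ$. The cocharacter $\mu_B$ is the sum of an element $\mu_Z\in X_*(Z)_\Q$ and a non-positive combination of simple coroots. Therefore
\[i\leq\langle\chi,\mu_B\rangle\leq\langle\chi,\mu_Z\rangle .\]
The restriction of $\chi$ to $Z$ is $\gamma$-invariant, so it is determined by its restriction to $(Z^\gamma)^\circ\subset A$. Since $\gamma$ and $\chi_A$ are defined over $\Qp$, it is invariant under $\Gal(\Qpbar/\Qp)$. By Theorem \ref{kottwitz}(ii), $\nu$ is the Galois average of $\mu_Z$. Thus $\langle\chi,\mu_Z\rangle=\langle\chi,\nu\rangle=\langle\chi_A,\nu\rangle$.
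\end{proof}

\begin{prop}\label{wa}
Let $x\in\Fcal(K)\cap\Fcal_1$. Then $D_x(V)$ is weakly admissible for every $V\in\Rep L$. There is a crystalline representation $\rho_x:\Gamma_K\to L(\Qp)$ of Hodge type $\mu$ whose functor $D_{\cris}$ is $D_x$.
\end{prop}
\begin{proof}
Let $D'\subset\omega_\tau(V)$ be $\phi$-stable of dimension $r$, and consider the line
\[\ell=\big(\textstyle\bigwedge^rD'\big)\otimes_{K_0}\Qb\subset\big(\bigwedge^rV\big)\otimes\Qb .\]
It is stable under $b\sigma$ and under $\gamma$, hence under $A$. Let $\chi_A$ be the character of $A$ on $\ell$. The group $A(\Qp)$ commutes with $b\sigma$, so it acts on $\ell$ by scalars in $\Qp$. As it is Zariski dense in $A$, the character $\chi_A$ is defined over $\Qp$.

The slope of $\ell$ is $t_N(D')$, and slopes are the weights of $\nu$. So $t_N(D')=\langle\chi_A,\nu\rangle$. On the other hand $\ell\subset\Fil_x^{t_H(D')}$. Lemma \ref{degree} gives $t_H(D')\leq t_N(D')$. For $D'=\omega_\tau(V)$ the two sides are $\langle\det_V,\mu\rangle$ and $\langle\det_V,\nu\rangle$, and these agree because $\kappa(b)=\mu^\natural$.

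By Theorem \ref{known}(ii) we obtain an exact tensor functor $V\mapsto V_{\cris}(D_x(V))$ to crystalline representations of $\Gamma_K$. Its underlying fibre functor depends only on the base change of $D_x$ to $\Kb$. This base change is defined on all of $\Rep L^\circ$ by $(b,\Fil_x)$, and it takes weakly admissible values there, since weak admissibility passes to direct summands. By Theorem \ref{known}(iii) the fibre functor is isomorphic to the forgetful functor on $\Rep L^\circ$, and hence on $\Rep L$. The action of $\Gamma_K$ by tensor automorphisms is the required $\rho_x$.
\end{proof}

\subsection{The monodromy group}
For a $\gamma$-stable subspace $\rf'\subset\rf$ let $M(\rf')\subset L_C^\circ$ be the smallest closed connected subgroup whose Lie algebra contains $\rf'$. Consider the orbits
\begin{equation}\label{orbits}
M(\rf')\cdot x_0\subset\Fcal_C,\qquad x_0\ \text{a fixed point of}\ T.
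\end{equation}
By Lemma \ref{generic}(iii) they are finite in number. Let $\Fcal_2\subset\Fcal_C$ be the complement of the closures of those orbits \eqref{orbits} that are not dense. Again this is a dense Zariski open subset.

\begin{proof}[Proof of Theorem \ref{existence}]
Choose $x\in\Fcal(K)\cap\Fcal_1\cap\Fcal_2$, and let $H\subset L$ be the Zariski closure of the image of $\rho_x$. The functor $D_{\dR}\otimes_KC$ is a filtered fibre functor on $\Rep H$. Its automorphism group $H'$ is a subgroup of $L_{\tau,C}=L_C$, and it is conjugate to $H_C$ under $L(C)$. It contains the tensor automorphism $\phi^f=\gamma$. Consequently $A_C\subset H'$, and both $H'$ and $H$ meet every component of $L$. By Theorem \ref{known}(i) the filtration is given by a cocharacter $\mu'$ of $H'$. Then $\Fil_x=\Fil_{\mu'}$, so $\mu'$ is $L^\circ(C)$-conjugate to $\mu$. Put $\hf=\Lie H$ and $\hf'=\Lie H'$.

\emph{Step 1: the $H'^\circ$-orbit of $x$ is open.} A maximal torus $T'$ of $H'$ that contains $A_C$ lies in the centralizer of $A_C$ in $L_C^\circ$, which is $T$. So $T'=(T\cap H')^\circ$. Put $\rf'=\hf'\cap\rf$. The group $M(\rf')\subset H'$ is normalized by $T'$, and $\hf'=\Lie T'\oplus\rf'$ by Lemma \ref{generic}(iii). Hence $H'^\circ=M(\rf')\,T'$. Since $\mu'$ is conjugate under $H'^\circ$ to a cocharacter of $T'$, the orbit $H'^\circ\cdot x$ is one of the orbits \eqref{orbits}. As $x\in\Fcal_2$, this orbit is dense, and therefore open.

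\emph{Step 2: $H$ contains the derived group of $L^\circ$.} By Step 1,
\[\hf'+\Fil^0_x\lf_C=\lf_C .\]
Now $\lf_C/\hf'=D_{\dR}(\lf/\hf)\otimes_KC$. So all weights of the crystalline representation $\lf/\hf$ are $\geq0$. Since $\nu$ is central, $D_{\cris}(\lf)$ is isoclinic of slope zero, and so is its quotient $D_{\cris}(\lf/\hf)$. By weak admissibility the weights of $\lf/\hf$ add up to $0$. Hence they all vanish.

It follows that $\hf'$ contains all weight spaces of $\mu'$ in $\lf_C$ of non-zero weight. The Lie algebra generated by these spaces is normalized by the space of weight zero, so it is an ideal. Thus $\hf'$ contains every simple ideal on which $\mu'$ acts non-trivially. The set of simple ideals contained in $\hf'$ is stable under $\pi_0(L)$, because $H'$ meets every component. It is therefore also the set of simple ideals contained in $\hf_C$, which is stable under $\Gal(\Qpbar/\Qp)$. By (M3$'$) it consists of all simple ideals.

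\emph{Step 3: conclusion.} By Step 2, $H^\circ$ is normalized by $L^\circ$, and so it is normal in $L=H L^\circ$. In particular $H^\circ_C=H'^\circ$. This group contains $\mu'$, so $N_\mu\subset H$. Let $Q$ be a commutative quotient of $L$. The map $T\to Q^\circ_C$ is onto, and $\gamma$ acts with finite order on $T$ and trivially on $Q_C$. Hence $A_C=(T^\gamma)^\circ$ maps onto $Q^\circ_C$. Since $A_C\subset H_C$ and $H$ meets every component of $L$, the map $H\to Q$ is onto.
\end{proof}

For simply connected groups the same list answers the question for all Hodge--Tate representations.

\begin{cor}\label{sc}
For a simply connected semisimple group $G$ over $\Qp$ the following are equivalent.

\noindent{\rm (i)} There is a crystalline representation $\Gamma_K\to G(\Qp)$ with Zariski dense image.

\noindent{\rm (ii)} There is a Hodge--Tate representation $\Gamma_K\to G(\Qp)$ with Zariski dense image.

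\noindent{\rm (iii)} Every almost $\Qp$-simple factor of $G$ is isotropic over $K$.
\end{cor}
\begin{proof}
Clearly (i) implies (ii). Assume (ii). Then $D_{\mathrm{HT}}$ is a graded fibre functor on $\Rep G$ over $K$. By Kneser's theorem $H^1(K,G)$ is trivial, so the grading is given by a cocharacter of $G_K$. If this cocharacter were trivial in one factor, then $I_K$ would have finite image in that factor by \cite{Sen}. The image of $\Gamma_K$ in the factor would be virtually commutative, and hence not dense. This proves (iii). Finally, assume (iii), and let $\mu$ be a cocharacter over $K$ that is non-trivial in each factor. Then $(1,\mu)$ is a monodromy datum, and (i) follows from Theorem \ref{main1}.
\end{proof}

In the examples we say that a group over $\Qp$ \emph{occurs} if it is the algebraic monodromy group of a crystalline representation of $\Gamma_K$.

\begin{expl}
Let $L$ be connected reductive, and suppose that its adjoint group has no anisotropic simple factor. Take $g=1$ and a general cocharacter of a maximal split torus. This shows that $L$ occurs for every $K$. In particular all $\Qp$-forms of the exceptional groups occur for $K=\Qp$.
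\end{expl}

\begin{expl}
Let $D$ be a central division algebra over $\Qp$ with invariant $a/n$ in lowest terms, $n>1$. Let $L$ be the quotient of $\SL_1(D)$ by its central subgroup of order $m$, where $m\mid n$. Every $g\in L(\Qp)$ is compact, and $\kappa(g)$ takes every value $j\in\Lambda=\frac1m\Z/\Z$. Over $K$ the adjoint group of $L_{g\sigma^f}$ belongs to the central simple algebra of degree $n$ with invariant $da/n\pm ej$, where $e=d/f$. A monodromy datum exists if and only if, for some $j$, this algebra is not a division algebra. Hence $L$ occurs if and only if some prime divisor of $n$ divides $d$ or does not divide $n/m$. The cases $m=1$ and $m=n$ were stated in the introduction.
\end{expl}

\begin{expl}
Let $L$ be the orthogonal group of the norm form of a quadratic \'etale $\Qp$-algebra $F$. In a monodromy datum $g$ is a reflection, and $\mu$ is a non-trivial cocharacter over $\Kb$ with $\sigma_K(\mu)=\mu^{-1}$. So $L$ occurs if and only if $F\otimes_{\Qp}K$ is the unramified quadratic field extension of $K$.
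\end{expl}

\section{Unipotent radicals and coefficients}

\subsection{Lifting through the unipotent radical}
Let $E$ be a finite extension of $\Qp$, and let $G$ be a linear algebraic group over $E$. We choose a Levi decomposition $G=U\rtimes L$. A representation $\rho:\Gamma_K\to G(E)$ can be written as $\rho(s)=u(s)\rho_L(s)$. The image of $u(s)$ in $\bar U$ is a cocycle, and we denote its class by
\[\xi(\rho)\in H^1(K,\bar U).\]
This is the class of the extension $W=\bar U\oplus E\,w$ of $E$ by $\bar U$, where $L$ fixes $w$, and $u\in U$ fixes $\bar U$ and sends $w$ to $w+\bar u$. If $\rho$ is crystalline, then $\xi(\rho)$ lies in the subspace $H^1_f(K,\bar U)$ of crystalline extensions. By Bloch and Kato \cite[3.8.4]{BlochKato}, every crystalline representation $V$ satisfies
\begin{equation}\label{BK}
\dim_{\Qp}H^1_f(K,V)=\dim_{\Qp}V^{\Gamma_K}+\dim_{\Qp}D_{\dR}(V)/\Fil^0 .
\end{equation}

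The following reduction to $\bar U$ is familiar from differential Galois theory \cite{Kovacic}.

\begin{lem}\label{dense}
Suppose that $\rho_L$ has Zariski dense image in $L$. Then $\rho$ has Zariski dense image in $G$ if and only if the map
\[\Hom_L(\bar U,V)\longrightarrow H^1(K,V),\qquad \pi\longmapsto\pi_*\xi(\rho),\]
is injective for every irreducible representation $V$ of $L$ over $E$.
\end{lem}
\begin{proof}
A non-zero $\pi$ gives a surjection $G\to V\rtimes L$. If $\pi_*\xi(\rho)=0$, then the image of $\Gamma_K$ in $V\rtimes L$ lies in a conjugate of $L$, so $\rho$ does not have dense image.

Conversely, suppose that the Zariski closure $H$ of the image is not $G$. Since $H$ maps onto $L$, we have $H\cap U\neq U$. As $U$ is nilpotent, the image of $H\cap U$ in $\bar U$ is a proper subrepresentation. Choose a non-zero map $\pi$ from $\bar U$ to an irreducible $V$ that kills it. The image of $H$ in $V\rtimes L$ is then the graph of an algebraic cocycle $L\to V$. This cocycle is a coboundary because $\Rep L$ is semisimple. Hence $\pi_*\xi(\rho)=0$.
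\end{proof}

\begin{prop}\label{lift}
Let $E=\Qp$, and let $\rho_L:\Gamma_K\to L(\Qp)$ be crystalline. Every class $\xi\in H^1_f(K,\bar U)$ is equal to $\xi(\rho)$ for a crystalline lift $\rho:\Gamma_K\to G(\Qp)$ of $\rho_L$.
\end{prop}
\begin{proof}
For $V\in\Rep G$ let $(\omega(V),\phi,\Fil)$ be the filtered $\phi$-module of $V$, where $\Gamma_K$ acts through $\rho_L$ and $L\subset G$. Let $U'$ be the unipotent radical of the $K_0$-group $\Aut^\otimes(\omega)$. Its abelianization is the vector group $D_{\cris}(\bar U)$, and it acts on $\omega(W)=D_{\cris}(\bar U)\oplus K_0w$ by translating $w$.

The class $\xi$ corresponds to an extension of filtered $\phi$-modules. We can write it as $D_{\cris}(\bar U)\oplus K_0w$, where the Frobenius sends $w$ to $w+\bar u$ and the filtration is split by $w+\bar u'$, for some $\bar u\in D_{\cris}(\bar U)$ and $\bar u'\in D_{\dR}(\bar U)$. Lift these elements to $u\in U'(K_0)$ and $u'\in U'(K)$, and put
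\[D(V)=(\omega(V),\,u\circ\phi,\,u'\Fil).\]
This is an exact tensor functor on $\Rep G$, and $D(W)$ is the given extension. If $U$ acts trivially on $V$, then $D(V)=(\omega(V),\phi,\Fil)$ is weakly admissible. Every $V$ is a successive extension of such representations, and weak admissibility is stable under extensions. So all $D(V)$ are weakly admissible.

The fibre functor $V\mapsto V_{\cris}(D(V))$ is identified with the forgetful functor on $\Rep(G/U)$. The extensions of this identification to $\Rep G$ form a torsor under $U$, which has a $\Qp$-point since $U$ is unipotent. Such a point turns the action of $\Gamma_K$ into the required lift.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Let $\rho_L:\Gamma_K\to L(\Qp)$ be crystalline of Hodge type $\mu$, with dense image. By \eqref{BK} the right hand side of \eqref{bound} is $\dim H^1_f(K,V)$. The necessity of the conditions therefore follows from Theorem \ref{main1} and Lemma \ref{dense}.

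Conversely, let $(g,\mu)$ be a monodromy datum satisfying \eqref{bound}, and choose $\rho_L$ by Theorem \ref{main1}. Write $\bar U=\bigoplus_i V_i^{m_i}$ with distinct irreducible $V_i$. The inequality for $V_i$ says that $H^1_f(K,V_i)$ has dimension at least $m_i$ over the division algebra $\End_L(V_i)$. For each $i$ choose $m_i$ classes that are linearly independent over this algebra. Together they define a class $\xi\in H^1_f(K,\bar U)$. The lift provided by Proposition \ref{lift} has dense image by Lemma \ref{dense}.
\end{proof}

\begin{cor}
A closed $\Qp$-subgroup $G\subset\GL(V)$ is, together with $V$, the algebraic monodromy group of the rational Tate module of a $p$-divisible group over $\Ocal_K$ if and only if a Levi subgroup $L\subset G$ has a monodromy datum $(g,\mu)$ that satisfies the inequalities \eqref{bound} and for which the weights of $\mu$ on $V$ lie in $\{0,-1\}$.
\end{cor}
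\begin{proof}
By the theorem of Breuil and Kisin \cite[2.2.6]{Kisin}, these Tate modules are exactly the crystalline representations with weights in $\{0,-1\}$. Now apply Theorem \ref{main2}.
\end{proof}

\subsection{Algebraically closed coefficients}
A continuous representation $\Gamma_K\to G(\Qpbar)$ takes values in $G(E)$ for a finite extension $E$ of $\Qp$ over which $G$ is defined. It is called crystalline if it is crystalline as a representation with values in $(\Res_{E/\Qp}G)(\Qp)$.

\begin{proof}[Proof of Theorem \ref{main3}]
Let $\rho$ be crystalline with dense image. Then $\pi_0(G)$ is cyclic by Remark \ref{unram}. The functor $D_{\dR}$ on $\Rep L$ is the product of $d$ filtered fibre functors over $\Qpbar$, one for each embedding of $K$. By Theorem \ref{known}(i) these filtrations are given by cocharacters $\mu_1,\dots,\mu_d$ of $L$. Now (i) follows from Remark \ref{unram}, and (ii) follows from Lemma \ref{dense} and \eqref{BK}.

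For the converse, let $N\subset L$ be the normal subgroup in (i). Choose $g\in L(\Qpbar)$ of finite order $r$ that generates $\pi_0(L)$. Such an element exists, because every component contains a semisimple element and torsion points are dense in diagonalizable groups. Choose a finite Galois extension $E$ of $\Qp$ that contains the unramified extension of $K$ of degree $r$, and over which $G$, $L$, $g$, the $\mu_i$ and the irreducible summands of $\bar U$ are defined. We regard all of them as objects over $E$. Put
\[\widetilde L=(\Res_{E/\Qp}L^\circ)\cdot\langle g\rangle\subset\Res_{E/\Qp}L .\]

A family $(\lambda_\iota)$ of $E$-rational cocharacters of $L$, indexed by $\iota\in\Gal(E/\Qp)$, defines a cocharacter $\mu$ of $\widetilde L$ over $E$, whose $\iota$-component is $\iota_*\lambda_\iota$. An element $s\in\Gal(E/\Qp)$ acts on such families by moving $\lambda_\iota$ to the index $s\iota$. Let $\deg:\Gal(E/K)\to\Z/r$ be the unramified character that sends Frobenius to $1$. Choose representatives $\iota_1,\dots,\iota_d$ of $\Gal(E/K)\backslash\Gal(E/\Qp)$, and set
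\[\lambda_{s\iota_i}=g^{\deg s}\,\mu_i\,g^{-\deg s}\qquad\text{for } s\in\Gal(E/K).\]
Then $\mu$ is fixed by $I_K$, and $(g,\mu)$ satisfies (M1) and (M2) for $\widetilde L$. By (i), every simple ideal of $\Lie L_{\Qpbar}$ has a conjugate under $\langle g\rangle$ on which some $\mu_i$ acts non-trivially. This gives (M3$'$).

Let $\rho_L:\Gamma_K\to\widetilde L(\Qp)\subset L(E)$ and $H\subset\widetilde L$ be as in Theorem \ref{existence}. The Zariski closure of the image of $\rho_L$ in $L$ is the image of $H_E$ under the natural surjection $\widetilde L_E\to L$. The group $N_\mu$ contains all Galois conjugates of $\mu$, so its image is a normal subgroup of $L$ that contains every $\lambda_\iota$. Hence it contains $N$. Moreover $H$ maps onto the image of $\widetilde L$ in the commutative group $\Res_{E/\Qp}(L/N)$, so $H_E$ maps onto $L/N$. Thus $\rho_L$ has dense image in $L$.

Let $V$ be a representation of $L$ over $E$. On the underlying $\Qp$-vector space $\mu$ has $[E:K]\sum_i n_{\mu_i}(V)$ negative weights. So \eqref{BK} gives
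\[\dim_EH^1_f(K,V)=\dim_EV^L+\sum_{i=1}^dn_{\mu_i}(V).\]
As in the proof of Theorem \ref{main2}, condition (ii) now provides a class $\xi\in H^1_f(K,\bar U)$ for which the maps of Lemma \ref{dense} are injective. Proposition \ref{lift}, applied to $(\Res_{E/\Qp}U)\rtimes\widetilde L$, gives a crystalline lift $\rho:\Gamma_K\to G(E)$ with $\xi(\rho)=\xi$. Its image is Zariski dense by Lemma \ref{dense}.
\end{proof}

The last examples compare the two kinds of coefficients.

\begin{expl}
Over $\Qpbar$ every connected reductive group occurs, and a group with semisimple identity component occurs if and only if its component group is cyclic. The group $\Gm^r\rtimes\{\pm1\}$, where $-1$ acts by inversion, occurs over $\Qpbar$ if and only if $r\leq d$. For $r>0$ its split form over $\Qp$ does not occur for any $K$.
\end{expl}

\begin{expl}
Let $G=(\Ga^r\times\Ga^s)\rtimes\Gm$, where $\Gm$ acts on the two factors with weights $1$ and $-1$. Over $\Qpbar$ this group occurs if and only if $r+s\leq d$. Over $\Qp$ it occurs if and only if in addition $rs=0$. For $k\geq1$ the group $(\mathrm{Sym}^k)^{\oplus m}\rtimes\SL_2$ occurs, with either kind of coefficients, if and only if $m\leq d\lceil k/2\rceil$.
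\end{expl}

\end{document}
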